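\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\cQ{\mathcal Q} \def\cN{\mathcal N} \def\cD{\mathcal D}
\def\vol{\operatorname{vol}} \def\dist{\operatorname{dist}}
\def\tr{\operatorname{tr}} \def\Int{\operatorname{int}}

\title{Generic transitivity of reversible Finsler geodesic flows\\
via perfect matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, on every closed connected manifold of dimension at least two, a $C^2$-generic reversible Finsler metric has a geodesic which is dense in the unit tangent bundle. The same holds for Reeb flows reversed by a free involution. The usual connecting lemmas do not apply, because an orbit may come back along itself in the opposite direction. We replace the flow by a finite weighted network and obtain the connecting orbit from Edmonds' theorem on perfect matchings.
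\end{abstract}

\noindent
{\it Mathematics Subject Classification} (2020): 37C20, 53D25, 53C60, 37J39, 05C70.

\section{Introduction}

A $C^1$-generic system is known to have a dense orbit in each of the following classes:
\begin{itemize}
\item[(G1)] volume preserving diffeomorphisms \cite{BC},
\item[(G2)] symplectic diffeomorphisms \cite{ABC},
\item[(G3)] incompressible flows \cite{Be}, and Hamiltonian flows on the components of generic energy levels \cite{BFRV}.
\end{itemize}
These results rest on Hayashi's connecting lemma \cite{Ha,Ar} and its extension to pseudo-orbits by Bonatti and Crovisier \cite{BC}.

Geodesic flows have an additional symmetry, the reversal of time. The closing lemma \cite{PR} has been adapted to this symmetry in several settings:
\begin{itemize}
\item[(C1)] reversible area preserving maps in the $C^1$-topology \cite{BR},
\item[(C2)] Riemannian metrics in the $C^1$-topology \cite{Ri},
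\item[(C3)] Riemannian metrics on surfaces in the $C^\infty$-topology \cite{Cl1,Cl2}.
\end{itemize}

Connecting orbits is a different matter. When a pseudo-orbit visits a small region twice, Hayashi's method deletes the loop between the visits. In a reversible system a perturbation also acts on the orbits which cross the region backwards, and the loop between two visits in opposite directions cannot be deleted. As far as we know, whether (G1)--(G3) have an analogue for reversible geodesic flows has remained open, even on surfaces. We answer this question for Finsler metrics in all dimensions.

Let $M$ be a closed connected manifold of dimension at least two.

\begin{Def}
A {\it reversible $C^2$ Finsler metric} on $M$ is a function $F$ on $TM$ which is positive and $C^2$ off the zero section, satisfies $F(\lambda v)=|\lambda|F(v)$ for all $\lambda\in\R$, and whose square has positive definite fibre Hessian. We give the set of these metrics the topology of $C^2$ convergence on a sphere bundle.
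\end{Def}

This is a Baire space, and its topology corresponds to the $C^1$-topology for the Hamiltonian vector fields.

\begin{Thm}\label{thm:finsler}
The reversible $C^2$ Finsler metrics on $M$ which have a geodesic dense in the unit tangent bundle form a residual set.
\end{Thm}

In particular there are such metrics arbitrarily $C^2$-close to the round $2$-sphere and to a flat $2$-torus. The topology cannot be replaced by $C^r$ with $r$ large: near a non-flat torus of revolution, the KAM theorem gives invariant tori which divide the unit tangent bundle. Our perturbations are not Riemannian, and we do not settle the corresponding question within the class of Riemannian metrics.

Theorem \ref{thm:finsler} is a case of a statement on contact forms. Let $Y$ be a closed connected manifold of dimension $d+1\ge3$, with a smooth contact form $\alpha_0$ and a smooth fixed-point-free involution $\sigma$ such that $\sigma^*\alpha_0=-\alpha_0$.

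\begin{Def}
A function $h$ on $Y$ is {\it even} if $h\circ\sigma=h$. A {\it reversible contact form} is a form $e^h\alpha_0$ with $h$ even.
\end{Def}

\begin{Thm}\label{thm:main}
Let $U,V\subset Y$ be nonempty open sets. The smooth reversible contact forms which have a Reeb orbit meeting both $U$ and $V$ are $C^2$-dense among all reversible $C^2$ contact forms. Consequently a $C^2$-generic reversible contact form has a dense Reeb orbit.
\end{Thm}

The paper is arranged as follows. Section \ref{sec:forms} contains the local perturbation lemma and the reduction of Theorem \ref{thm:finsler} to Theorem \ref{thm:main}. In Section \ref{sec:tower} we build a symmetric version of the topological tower of \cite{BC}. In Section \ref{sec:metric} we put a metric on its base. This takes the place of the linear algebra in Pugh's closing lemma, and it uses the variational principle behind Tyler's estimator \cite{Ty}. In Section \ref{sec:network} we replace the flow by a finite network. Approximation of conservative maps by permutations goes back to Lax \cite{Lax}; here we use Beck--Fiala rounding \cite{BF} and a summation over scales in the manner of Laczkovich \cite{La}. In Section \ref{sec:connect} we find a path which uses no node of the network twice, in either direction. The relation between such paths and matchings is classical (see \cite{GK}), and the path is supplied by Edmonds' theorem \cite{Ed}.

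\section{Reversible contact forms}\label{sec:forms}

Let $Y$ be the bundle of rays in $T^*M$, let $\sigma$ be induced by $p\mapsto-p$, and let $\alpha_0$ be the Liouville form on a Riemannian unit sphere bundle. If $F^*$ is the dual norm of $F$, restricted to that bundle, the Legendre map conjugates the geodesic flow of $F$ to the Reeb flow of $\alpha_0/F^*$. The map $F\mapsto-\log F^*$ is a homeomorphism onto an open set of even $C^2$ functions. Hence Theorem \ref{thm:main} implies Theorem \ref{thm:finsler}.

From now on $Y$ is general. We fix a $\sigma$-invariant Riemannian metric on $Y$. The Reeb flow $\varphi^t$ of a reversible form $\alpha$ satisfies $\sigma\varphi^t=\varphi^{-t}\sigma$.

\begin{Lem}\label{lem:noself}
No orbit contains both $y$ and $\sigma y$.
\end{Lem}
\begin{proof}
If $\sigma y=\varphi^ty$, then $\varphi^{t/2}y$ is fixed by $\sigma$.
\end{proof}

The orbits project to the {\it leaves} of a foliation of $Z=Y/\sigma$. A point of $Y$ is the same as a point of $Z$ together with a direction along its leaf. The transverse measure $\vol=|(d\alpha)^{d/2}|$ is invariant under the flow and under $\sigma$.

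\begin{Lem}\label{lem:countable}
The smooth reversible forms with at most countably many closed orbits are $C^\infty$-dense among smooth reversible forms.
\end{Lem}
\begin{proof}
Take a sequence of even functions $h_i$ which is bounded in $C^\infty$ and spans a dense subspace of the smooth even functions. For $c\in\ell^1$, let $\varphi_c$ be the Reeb flow of $e^{\sum c_ih_i}\alpha$. Consider the map $(c,y,T)\mapsto(y,\varphi_c^Ty)$ on the open set where $T>0$ and $\varphi_c^ty\ne y$ for $0<t\le2T/3$.

If $\varphi_c^Ty=y$, then $T$ is the least period. A function which vanishes on this orbit and is supported near one of its points can produce any transverse first variation of $\varphi_c^Ty$. By Lemma \ref{lem:noself} it may be made even without changing it near the orbit. Hence the map is transverse to the diagonal. The preimage of the diagonal projects to $\ell^1$ by a Fredholm map of index one. By the Sard--Smale theorem \cite{Sm}, its fibre over a generic $c$ is a one-dimensional submanifold of $Y\times\R$. Each closed orbit gives a component of this fibre.
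\end{proof}

We fix a form $\alpha$ as in Lemma \ref{lem:countable}, and multiply it by a constant so that all periods exceed $2$. Put $\xi=\ker\alpha$. For a small $r_0>0$ the maps
\[
\Psi_y(t,u)=\varphi^t(\exp_yu),\qquad 0\le t\le1,\quad u\in\xi_y,\quad |u|\le r_0,
\]
are charts, with bounds uniform in $y$, and each image is disjoint from its image under $\sigma$.

\begin{Lem}\label{lem:switch}
There is a constant $C_\alpha$ with the following property. Let $0<r\le r_0$, $0<\theta\le\frac14$ and $|u_0|,|u_1|\le\theta r$. Then there is a smooth even function $k$ with $\|k\|_{C^2}\le C_\alpha\theta$, supported in $\Psi_y([\frac14,\frac34]\times\{|u|\le r\})$ and its $\sigma$-image, such that a Reeb orbit of $e^k\alpha$ runs from $\Psi_y(0,u_0)$ to $\Psi_y(1,u_1)$ inside $\{|u|\le\theta r\}$.
\end{Lem}
\begin{proof}
In the chart, $\alpha=dt+\lambda$, where $\lambda$ is a $1$-form in the variable $u$. Let $c(t)=(t,u(t))$ with $u(t)=u_0+\beta(t)(u_1-u_0)$, where $\beta$ is a fixed function which rises from $0$ to $1$ on $[\frac14,\frac34]$. If $r_0$ is small, then $\alpha(\dot c)\ge\frac12$. Put
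\[
w(t)=\frac{d\lambda_{u(t)}(\dot u(t),\cdot)}{\alpha(\dot c(t))},\qquad
k=\langle w(t),u-u(t)\rangle\,\chi\Big(\frac{u-u(t)}r\Big).
\]
Here $\chi$ is a fixed cut-off function, equal to $1$ near $0$ and supported in $\{|u|\le\frac12\}$. Since $\langle w,\dot u\rangle=0$, along $c$ we have $dk(\dot c)=0$ and $\alpha(\dot c)\,dk=i_{\dot c}d\alpha$. So $i_{\dot c}\,d(e^k\alpha)=0$, and $c$ is a reparametrized orbit. The functions $u(t)$, $w(t)$ and their first two derivatives are $O(\theta r)$, which gives the bound on $k$. Finally we extend $k$ evenly.
\end{proof}

\section{Towers}\label{sec:tower}

A {\it section} is a compact $d$-dimensional submanifold $\Sigma\subset Y$ with smooth boundary which is transverse to the flow. We use the same letter for its image in $Z$. It is {\it $\ell$-separated} if $(t,z)\mapsto\varphi^tz$ is injective on $[-\ell,\ell]\times(\Sigma\sqcup\sigma\Sigma)$. Such a section lies in the interior of a slightly larger $\ell$-separated section $\Sigma^+$.

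\begin{Def}
A section $\Sigma$ is {\it regular} if
\begin{itemize}
\item[(R1)] every leaf meets $\partial\Sigma$ in at most $d+1$ points,
\item[(R2)] no closed leaf meets $\partial\Sigma$,
\item[(R3)] the leaf of almost every point of $\partial\Sigma$ meets $\Int\Sigma$.
\end{itemize}
\end{Def}

\begin{Lem}\label{lem:regular}
An $\ell$-separated section can be made regular by an arbitrarily small motion of its boundary in $\Sigma^+$.
\end{Lem}
\begin{proof}
Write $\Sigma=\{\psi\le0\}$, where $0$ is a regular value of $\psi:\Sigma^+\to\R$. The $(d+2)$-tuples of distinct points of $\Int\Sigma^+$ on a common leaf form a countable union of immersed $d$-manifolds. Take a finite-dimensional space of smooth functions which can assume arbitrary values at any $d+2$ points, and add to $\psi$ a small generic element of it. Equality of $d+2$ values has codimension $d+1$. By Sard's theorem, $\psi$ now takes no value at $d+2$ points of one leaf in $\Int\Sigma^+$.

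Let $E$ be the set of $z\in\Int\Sigma^+$ at which the restriction of $\psi$ to the leaf of $z$ attains its minimum. By Poincar\'e recurrence, the leaf of almost every $z\in E$ contains infinitely many points of $E$, and $\psi$ has the same value at all of them. So $E$ is a null set. By the coarea formula, $\{\psi\le c\}$ satisfies (R3) for almost every small $c$. It satisfies (R1) for all small $c$, and (R2) for all but countably many.
\end{proof}

Let $N$ be a positive integer and $\Sigma$ an $(N+1)$-separated section. The {\it tower} over $\Sigma$ is $\varphi^{[0,N]}\Sigma$. It is embedded in $Z$, and we identify it with $[0,N]\times\Sigma$. An orbit arc in $Y$ is {\it elementary} if, apart from its ends, its image in $Z$ lies in the tower or is disjoint from it.

\begin{Def}
An {\it $\varepsilon_0$-U-turn} is a finite sequence of elementary arcs such that each arc starts within distance $\varepsilon_0$ of the end of the preceding one, and the last arc ends within distance $\varepsilon_0$ of $\sigma y$, where $y$ is the initial point of the first.
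\end{Def}

\begin{Prop}\label{prop:tower}
Given $U,V$ and positive integers $N,m$, there are a regular $(N+1)$-separated section $\Sigma$ and $\varepsilon_0>0$ with the following properties.
\begin{enumerate}
\item The open set $Y_\Sigma\subset Y$ of points whose leaf meets $\Int\Sigma$ is connected and meets $U$ and $V$.
\item There is no $\varepsilon_0$-U-turn with at most $m$ arcs.
\end{enumerate}
\end{Prop}
\begin{proof}
Put $\ell=N+1$ and $T=10(d+2)\ell$. Let $\Pi$ be the compact set of periodic points of period at most $4T$. It is a countable disjoint union of circles. As $\dim Y\ge3$, its complement is connected and dense. A continuum is not a countable disjoint union of two or more nonempty closed sets (Sierpi\'nski), so the components of $\Pi$ are single orbits. By Lemma \ref{lem:noself} and compactness, $\Pi$ has a closed neighbourhood $\cN'$ in which no continuum contains a pair $y,\sigma y$. Choose an open neighbourhood $\cN$ of $\Pi$ with $\varphi^t(\overline{\cN})\subset\Int\cN'$ for $|t|\le2mT$. Then choose a compact, connected, $\sigma$-invariant set $Y_0\subset Y\setminus\Pi$ which contains $Y\setminus\cN$ and meets $U$ and $V$.

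Cover $Y_0$ by finitely many sets $\varphi^{(-1,1)}D_i$, where each $D_i$ is a small $2T$-separated disc. We construct by induction a regular $\ell$-separated section such that the open set
\[
O(\Sigma)=\varphi^{(-T+1,\,T-1)}(\Int\Sigma\cup\sigma\Int\Sigma)
\]
contains all $D_i$. Suppose it contains $D_1,\dots,D_{i-1}$, and let $z\in D_i\setminus O(\Sigma)$. By (R1), the orbit of $z$ meets $\Sigma\cup\sigma\Sigma$ at most $d+1$ times for $|t|<T-1$. Hence it misses this set during one of the intervals $[5k\ell-2\ell,\,5k\ell+2\ell]$, $0\le k\le d+1$. For each $k$ this is an open condition on $z$. So there are compact smooth domains $\Delta_k\subset D_i^+$, whose points satisfy the $k$-th condition and whose interiors cover $D_i\setminus O(\Sigma)$. Add the sections $\varphi^{5k\ell}\Delta_k$ to $\Sigma$. The result is $\ell$-separated and its set $O$ contains $D_1,\dots,D_i$. These properties survive the small change in Lemma \ref{lem:regular}, which completes the induction.

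Now delete the components of $\Sigma$ whose orbits do not lie in the component of $Y_\Sigma$ containing $Y_0$. A leaf through a remaining component cannot meet the interior of a deleted one. So $\Sigma$ is still regular, {\it 1} holds, and every point of $Y_0$ meets $\Sigma\cup\sigma\Sigma$ at some time $|t|\le T$.

It follows that an elementary arc spends time at most $2T$ in $Y_0$. A U-turn with at most $m$ arcs therefore spends time at most $2mT$ outside $\cN$. Suppose there are such U-turns with $\varepsilon_0\to0$. If infinitely many of them avoid $\cN$, a subsequence converges to an orbit arc from some $y$ to $\sigma y$, contrary to Lemma \ref{lem:noself}. Otherwise they eventually lie in $\cN'$, by the choice of $\cN$. A Hausdorff limit is then a continuum in $\cN'$ containing a pair $y,\sigma y$, which is again impossible.
\end{proof}

The points of $\{0,N\}\times\Sigma$ are called {\it ports}. The components $\{0\}\times\Sigma_i$ and $\{N\}\times\Sigma_i$, $1\le i\le I$, are called {\it faces}. By Poincar\'e recurrence, the leaf leaving the tower at almost any port comes back to it at another port. We call the unoriented arc between the two ports an {\it excursion}. The set $X$ of excursions carries a measure $\mu$, and the sum of the images of $\mu$ under the two end points is $\vol$. The {\it type} of an excursion is the pair of faces containing its ends. We discard the types of measure zero.

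Let $e_1,\dots,e_I$ be the standard basis of $\R^I$. Put $e(p)=e_i$ on $\{0\}\times\Sigma_i$ and $e(p)=-e_i$ on $\{N\}\times\Sigma_i$. The {\it vector} of an excursion with ends $p,p'$ is $e(p)+e(p')$. It depends only on the type.

Choose a point of $U\cap Y_\Sigma$ whose leaf misses $\partial\Sigma$ and returns to the tower in both directions. If the point lies outside the tower, let $p_s$ be the port where its orbit next enters. Otherwise let $p_s$ be the port where its orbit last entered. In the same way choose a point of $V\cap Y_\Sigma$, and let $p_t$ be the port where its orbit last left the tower or will next leave it. Fix small neighbourhoods $P_s,P_t$ of these ports in the interiors of their faces. They have the following property.
\begin{itemize}
\item[(P)] Suppose a directed curve enters the tower at a port of $P_s$ and crosses it sufficiently close to the leaf of that port. Then the curve meets $U$, possibly after we prolong it backwards by an orbit arc. This arc lies outside the tower and outside a fixed neighbourhood of $[0,N]\times\partial\Sigma$. The same holds for $P_t$ and $V$, with time reversed.
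\end{itemize}

\begin{Lem}\label{lem:types}
Any two components of $\Sigma$ are joined by a chain of types, and $e(p_s)+e(p_t)$ lies in the span of the vectors of the types.
\end{Lem}
\begin{proof}
Let $\lambda\in\R^I$ be orthogonal to this span. To a directed crossing of the tower which enters at $p$, assign the value $\langle\lambda,e(p)\rangle$. Consecutive crossings along almost every orbit have the same value. Since crossings over $\Int\Sigma$ persist for nearby orbits, this defines a locally constant function on $Y_\Sigma$, which must be constant. Comparing the two chosen points gives $\langle\lambda,e(p_s)\rangle=-\langle\lambda,e(p_t)\rangle$. The first claim follows in the same way, by assigning to a crossing the class of its component under chains of types.
\end{proof}

\section{The metric on the base}\label{sec:metric}

For $1\le j\le N$, let $g_j(v)$ be the squared length of the $\xi$-component of $d\varphi^{j-1}(v)$, where $v\in T\Sigma^+$. These metrics on $\Sigma^+$ may be very different from each other. The next proposition holds with constants that do not depend on this.

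\begin{Prop}\label{prop:metric}
On $\Sigma^+$ there are a smooth metric $G$ with volume $\vol$, smooth metrics $G_j$ conformal to $g_j$, and $G$-symmetric endomorphisms $P_j\ge0$ of the tangent bundle such that
\[
G_j\ge G,\qquad \sum_{j=1}^NP_j=\mathrm{Id},\qquad
|P_jv|_{G_j}\le\frac dN\,|v|_G .
\]
\end{Prop}
\begin{proof}
At each point, minimize $\sum_j\log\tr(g_j^{-1}G)$ over the inner products $G$ with volume $\vol$. This function is proper. Along a curve $G(e^{sB}\cdot,\cdot)$, with $B\ne0$ symmetric and trace-free, each term has the form $\log\sum_ia_ie^{sb_i}$ with all $a_i>0$. So its second derivative is positive. Any two such inner products lie on one of these curves. Hence the minimizer is unique and nondegenerate, and it depends smoothly on the point.

Put $A_j=g_j^{-1}G$. The equation for a critical point is $\sum_jA_j/\tr A_j=(N/d)\,\mathrm{Id}$. Define
\[
G_j=(\tr A_j)\,g_j,\qquad P_j=\frac dN\,\frac{A_j}{\tr A_j}.
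\]
Since $A_j\le(\tr A_j)\,\mathrm{Id}$, we have $G_j\ge G$ and
\[
|P_jv|_{G_j}^2=\Big(\frac dN\Big)^2\frac{G(A_jv,v)}{\tr A_j}
\le\Big(\frac dN\Big)^2|v|_G^2 .\qedhere
\]
\end{proof}

Distances on $\Sigma^+$ refer to $G$ unless we say otherwise. A constant is called {\it absolute} if it depends only on $d$, and the letter $C$ denotes such constants. A constant is called {\it geometric} if it may also depend on the objects fixed so far, and we write $C'$ for these. It is essential that absolute constants do not depend on $N$ or $\Sigma$. In what follows $\rho>0$ is a scale which is chosen last and is as small as needed.

Choose $r_*>0$ so small that, for $z\in\Sigma$ and $r\le r_*$, the ball $B(z,r)$ in $\Sigma$ has volume between $r^d/C$ and $Cr^d$ and lies in a subset of $B(z,Cr)$ which is $2$-bi-Lipschitz to a Euclidean ball or half-ball. For $0\le k\le k_*$, let $\cQ_k$ be the Voronoi partition of $\Sigma$ given by a maximal $2^k\rho$-separated set. Here $k_*$ is the largest integer with $2^{k_*}\rho\le r_*/10$.

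The members of $\cQ_0$ are called {\it cells}. Two distinct cells are {\it adjacent}, written $Q\sim Q'$, if their centres are at distance at most $4\rho$. A cell has at most $C$ neighbours. For a function $F$ which is constant on each cell, put
\[
\|dF\|=\sum_{Q\sim Q'}|F(Q)-F(Q')| .
\]
We write $\|dF\|_B$ for the part of this sum over the cells which meet $B$, and $F_B$ for the mean of $F$ on $B$. Put $q=d/(d-1)$.

\begin{Lem}\label{lem:sobolev}
If $B=B(z,r)$ with $\rho\le r\le r_*$, then
\[
\|F-F_B\|_{L^q(B)}\le C\rho^{d-1}\|dF\|_{B(z,Cr)} .
\]
On each component of $\Sigma$ we have $\|F-F_{\Sigma_i}\|_{L^q(\Sigma_i)}\le C'\rho^{d-1}\|dF\|$.
\end{Lem}
\begin{proof}
Take a partition of unity $\{\chi_Q\}$ with $|\nabla\chi_Q|\le C/\rho$, subordinate to the balls of radius $2\rho$ about the centres. Put $\tilde F=\sum F(Q)\chi_Q$. On any union of cells, both $\|\nabla\tilde F\|_{L^1}$ and $\|F-\tilde F\|_{L^q}$ are at most $C\rho^{d-1}$ times the corresponding part of $\|dF\|$. Apply the Sobolev--Poincar\'e inequality to $\tilde F$. On a ball or half-ball its constant is independent of the radius.
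\end{proof}

\section{The network}\label{sec:network}

We use a large absolute constant $\kappa$ and a small geometric constant $\delta>0$. Both are fixed in the proof of Proposition \ref{prop:weights}. Put
\[
W=\delta\rho^{1-d}.
\]
Since $d\ge2$, we have $W\to\infty$ as $\rho\to0$.

An excursion may run along the side of the tower, where it would be affected by our perturbation. Let $\Lambda$ be the set of points of $\Sigma^+\setminus\Sigma$ within distance $7\rho$ of $\Sigma$. A {\it pass} of an excursion is a sub-arc $[0,N]\times\{z\}$ with $z\in\Lambda$.

\begin{Lem}\label{lem:passes}
For small $\rho$ there is a set of excursions, called {\it forbidden}, whose measure is at most $\delta\rho/(10\kappa)$ and outside of which every excursion has at most $2(d+1)$ passes.
\end{Lem}
\begin{proof}
Let $E_{T'}$ be the closed set of $z\in\Sigma^+$ whose leaf does not meet $\Int\Sigma$ for $|t|\le T'$. By (R3) we can fix $T'$ so that $E_{T'}\cap\partial\Sigma$ has area at most $\delta/(100\kappa)$. Since $E_{T'}$ is closed, $\vol(E_{T'}\cap\Lambda)\le\delta\rho/(10\kappa)$ for small $\rho$. Forbid the excursions which have a pass over $E_{T'}\cap\Lambda$.

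In any other excursion, every pass occurs within time $T'$ of one of the two ends. If there were $d+2$ passes near one end for a sequence $\rho\to0$, the limiting orbit would meet $\partial\Sigma\cup\sigma\partial\Sigma$ at $d+2$ different times. This contradicts (R1) and (R2).
\end{proof}

The following is a form of the theorem of Beck and Fiala \cite{BF}.

\begin{Lem}\label{lem:round}
Let $f_1,\dots,f_n\ge0$ be measurable functions on a finite atomless measure space, with $\sum_if_i\le L$. Then there is a finite subset $S$ such that $|\sum_{x\in S}f_i(x)-\int f_i|\le L$ for all $i$.
\end{Lem}
\begin{proof}
Divide the space into pieces of measure at most $1$. The mean of $(f_i)$ on each piece lies in the convex hull of its values there. This gives finitely many points $x$ and weights $a_x\in[0,1]$ with $\sum_xa_xf_i(x)=\int f_i$.

Call $x$ floating if $0<a_x<1$, and call $i$ active if the sum of $f_i$ over the floating points exceeds $L$. As long as there are floating points, they outnumber the active indices. So we can move the floating weights, keeping the active sums fixed, until one more weight becomes $0$ or $1$. Repeat this until no point floats. The $i$-th sum changes only after $i$ has become inactive, and then by at most $L$.
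\end{proof}

We apply the lemma to $(X,\kappa\rho^{-d}\mu)$ and to the following functions of an excursion:
\begin{itemize}
\item[(a)] the number of its ends in $\{t\}\times Q$, for $t\in\{0,N\}$ and each cell $Q$;
\item[(b)] $(k+1)^{-2}$ times the number of its ends in $\{t\}\times(Q\cap Q')$, for $t\in\{0,N\}$, $Q\in\cQ_k$, $Q'\in\cQ_{k+1}$ and $0\le k<k_*$;
\item[(c)] for each cell $Q$, the number of its passes whose nearest cell is $Q$, counted as $0$ if the excursion is forbidden;
\item[(d)] the indicator functions of the types and of the forbidden set.
\end{itemize}
The sum of all these functions is bounded by an absolute constant which does not depend on $\kappa$. We obtain a finite set $S$ of excursions. From now on, {\it excursion} means a member of $S$ and {\it port} means an end of one.

For large $\kappa$, each cell has between $\kappa/C$ and $C\kappa$ ports at each end of the tower. At most $C\kappa$ passes of non-forbidden excursions are nearest to a given cell. Every type has at least $\rho^{-d}/C'$ excursions, and each of $P_s,P_t$ contains at least $\rho^{-d}/C'$ ports. At most $W/4$ excursions are forbidden.

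For every pair of ports $(0,a)$, $(N,b)$ over equal or adjacent cells, we introduce a {\it route}, namely the sequence
\[
z^j=\exp_a\big((P_1+\dots+P_j)v\big),\qquad v=\exp_a^{-1}b,\qquad 0\le j\le N .
\]
Here $\exp$ refers to $G$ and the $P_i$ are taken at $a$. Since $|v|\le6\rho$, Proposition \ref{prop:metric} gives, for small $\rho$,
\begin{equation}\label{eq:route}
\dist(a,z^j)\le6\rho,\qquad \dist_{G_j}(z^{j-1},z^j)\le12d\rho/N .
\end{equation}
Routes and excursions are both called {\it strands}. We also introduce two {\it terminals} $s,t$. We join $s$ to each port in $P_s$ and $t$ to each port in $P_t$ by a {\it terminal link}. For each terminal these links have equal weights, with sum $W$. So each has weight at most $C'\delta\rho$.

\begin{Prop}\label{prop:weights}
The constants $\kappa,\delta$ can be chosen so that the strands have weights with the following properties.
\begin{enumerate}
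\item All weights lie between two positive absolute constants, and those of the excursions are at most $2$.
\item At each port, the total weight of the routes equals the total weight of the excursion and the terminal links.
\end{enumerate}
\end{Prop}
\begin{proof}
First give every excursion weight $1$. The integral over $X$ of the vector of an excursion is zero. So by (d), the sum of the vectors over $S$ has size at most $C'$, and it lies in the span of the vectors of the types. By Lemma \ref{lem:types}, we can cancel this sum together with $W(e(p_s)+e(p_t))$ by adding to each type a total weight of absolute value at most $C'W$. We spread this weight evenly over the excursions of the type, which changes each weight by $O(\rho)$.

Let $w(p)$ be the total weight of the excursion and the terminal links at the port $p$. Then $w(p)\in[\frac12,2]$. Let $w_0,w_N$ be the measures on $\Sigma$ given by these weights at the two ends of the tower, and put $\nu=w_0-w_N$. By construction $\nu(\Sigma_i)=0$ for each $i$. We claim that, for an absolute constant $C_1$ independent of $\kappa$,
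\begin{equation}\label{eq:disc}
|\nu(F)|\le C_1\|dF\|
\end{equation}
for every $F$ which is constant on cells.

Write $\nu=\nu_1+\nu_2$, where $\nu_1$ is the difference of the counting measures of the ports. Let $E_kF$ be the function obtained by averaging $F$ on the members of $\cQ_k$. By (b), $|\nu_1(Q\cap Q')|\le C(k+1)^2$ for $Q\in\cQ_k$ and $Q'\in\cQ_{k+1}$. If $Q$ meets $Q'$, Lemma \ref{lem:sobolev} gives
\[
|F_Q-F_{Q'}|\le C\,2^{k(1-d)}\|dF\|_B
\]
for a ball $B$ of radius $C2^k\rho$ about the centre of $Q$. For each $k$ these balls have bounded overlap, once $r_*$ is small enough. Hence
\[
|\nu_1(F-E_{k_*}F)|\le\sum_{k<k_*}|\nu_1(E_kF-E_{k+1}F)|
\le C\sum_{k\ge0}(k+1)^22^{k(1-d)}\,\|dF\| ,
\]
and the series converges because $d\ge2$.

The remaining terms can be written as $\nu_1(E_{k_*}F)+\nu_2(F)=\int Fh\,d\!\vol$. Here $h$ has integral zero on each $\Sigma_i$, and $|h|\le C'(k_*^2+W)\le C'W$ for small $\rho$. By the second part of Lemma \ref{lem:sobolev}, these terms are at most $C'\delta\|dF\|$ in absolute value. We take $\delta$ so small that $C'\delta\le1$, and \eqref{eq:disc} follows.

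By \eqref{eq:disc} and the Hahn--Banach theorem, there is an antisymmetric function $f$ on pairs of adjacent cells with
\[
|f|\le2C_1,\qquad \nu(Q)=\sum_{Q'\sim Q}f(Q,Q') .
\]
Put $M(Q,Q')=1+\max(f(Q,Q'),0)$ for $Q\sim Q'$, and $M(Q,Q)=w_0(Q)-\sum_{Q'\sim Q}M(Q,Q')$. We fix $\kappa$ so large that $M(Q,Q)\ge1$ for all $Q$. The matrix $M$ has row sums $w_0(Q)$ and column sums $w_N(Q)$. We give the route from a port $a$ over $Q$ to a port $b$ over $Q'$ the weight
\[
M(Q,Q')\,\frac{w(a)}{w_0(Q)}\,\frac{w(b)}{w_N(Q')} .
\]
Both assertions follow.
\end{proof}

We are free to decrease $\delta$ later, since $\kappa$ does not depend on it. For a set $A$ of ports, let $b(A)$ be the number of strands with exactly one end in $A$.

\begin{Lem}\label{lem:iso}
Let $A$ contain at most half of the ports.
\begin{enumerate}
\item $|A|\le C'b(A)^q$.
\item For every $b_0$ there is a number $a_0$, depending only on $d$ and $b_0$, such that $b(A)\le b_0$ implies $|A|\le a_0$ when $\rho$ is small.
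\end{enumerate}
\end{Lem}
\begin{proof}
Let $F$ be the indicator function of the cells which have a port in $A$. All ports at opposite ends of equal or adjacent cells are joined by routes. So $\|dF\|\le Cb(A)$, and at most $b(A)$ cells have ports both in and out of $A$. By Lemma \ref{lem:sobolev}, each $\Sigma_i$ has at most $C'b(A)^q$ ports in $A$, or at most this many outside $A$.

If the same alternative holds for all components, {\it 1} follows. Otherwise, by Lemma \ref{lem:types}, some type joins two components with different alternatives. Each of its excursions is counted in $b(A)$ or has an end among the exceptional ports. So $\rho^{-d}\le C'b(A)^q$, and {\it 1} follows again.

If $b(A)\le b_0$, then by {\it 1} the support of $F$ has a bounded number of cells. So it is covered by the balls of radius $r_*$ about the at most $Cb_0$ cells which contribute to $\|dF\|$. For small $\rho$ it fills less than half of each of these balls. The first part of Lemma \ref{lem:sobolev} then bounds the number of its cells in each ball by $Cb_0^q$.
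\end{proof}

Next we group the strands which come close to each other. A {\it passage at level $j$} is either the $j$-th step $(z^{j-1},z^j)$ of a route, or the part over $[j-1,j]$ of a pass of a non-forbidden excursion. Its {\it position} is its coordinate in $\Sigma^+$ at time $j-1$. There is an absolute constant $m_1$ such that at most $m_1$ passages at a given level have their positions in a ball of radius $\rho$. Since $G_j\ge G$, the same is true for $G_j$-balls. Fix $0<\eta\le1/40$ and assume that
\begin{equation}\label{eq:N}
N\ge12d\,\eta^{-m_1-1}.
\end{equation}
The use of a gap between scales in the next lemma is taken from the proofs of the connecting lemma \cite{Ar,BC}.

\begin{Lem}\label{lem:cluster}
At each level $j$ there are disjoint sets of passages, called {\it clusters}, which contain all the route steps. Each cluster has a centre $z$, the position of one of its route steps, and a radius $r\le\rho$, such that the following hold in the metric $G_j$.
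\begin{enumerate}
\item Both end points of each passage in the cluster lie within $2\eta r$ of $z$.
\item All other passages at level $j$ have positions at distance greater than $r$ from $z$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $z$ be the position of a route step. For some $0\le k\le m_1$, no position has distance from $z$ in the interval $(\eta^{k+1}\rho,\eta^k\rho]$. Put $r=\eta^k\rho$, and take the set of passages with positions within $\eta r$ of $z$. It satisfies {\it 2}, and it satisfies {\it 1} by \eqref{eq:route} and \eqref{eq:N}. If two such sets meet, the one with the smaller radius is contained in the other, because $3\eta<1$. We keep the maximal sets.
\end{proof}

Clusters and ports are both called {\it nodes}. Each node has two {\it sides}, the lower and the upper one with respect to the time coordinate of the tower. The nodes cut every strand into {\it links}. Each link joins two sides and inherits the weight of its strand. A forbidden excursion is a single link. A terminal link is attached to the side of its port which faces away from the tower.

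By Proposition \ref{prop:weights}, the links at the two sides of a node $v$ have the same total weight. We call it $w(v)$. The number of strands meeting a node, and $w(v)$ itself, are bounded by absolute constants.

\section{Construction of connecting orbits}\label{sec:connect}

Let $\Gamma$ be the graph whose vertices are $s$, $t$ and the sides of the nodes. Its edges are the links, together with one {\it node edge} joining the two sides of each node. Define
\[
x(\text{link})=\frac{\text{its weight}}{W},\qquad
x(\text{node edge of }v)=1-\frac{w(v)}{W}.
\]
For small $\rho$ the function $x$ is nonnegative, and its sum over the edges at each vertex is $1$.

\begin{Thm}[Edmonds \cite{Ed}]\label{thm:edmonds}
Let $x\ge0$ be a function on the edges of a finite graph without loops. Suppose that the sum of $x$ over the edges at each vertex is $1$, and that its sum over the edges leaving each set with an odd number of vertices is at least $1$. Then $x$ is a convex combination of indicator functions of perfect matchings.
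\end{Thm}

\begin{Prop}\label{prop:odd}
There is an absolute constant $m$ such that, if the tower satisfies Proposition \ref{prop:tower} for this $m$, then $\Gamma$ and $x$ satisfy the hypotheses of Theorem \ref{thm:edmonds} for small $\delta$ and $\rho$.
\end{Prop}
\begin{proof}
A loop would be an arc of an excursion which leaves a side of a node and comes back to the same side. For small $\rho$ this is an $\varepsilon_0$-U-turn with one arc. So there are no loops.

Let $A$ be a set with an odd number of vertices. Its complement is also odd, so we may assume that the set $A_0$ of ports with both sides in $A$ contains at most half of the ports. Call a node {\it split} if exactly one of its sides is in $A$. Call a link {\it cut} if exactly one of its ends is in $A$, and let $c(A)$ be the total weight of the cut links. If two or more nodes are split, their node edges contribute at least $2-C/W\ge1$. Two cases remain.

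\medskip\noindent
{\bf No node is split.} Then $A$ contains exactly one terminal. The links of this terminal to the ports outside $A_0$ are cut, and they weigh at least $W-C'\delta\rho|A_0|$. Each strand counted in $b(A_0)$ contains a further cut link. By Lemma \ref{lem:iso},
\[
c(A)\ge W-C'\delta\rho\,|A_0|+|A_0|^{(d-1)/d}/C' .
\]
Since $\rho|A_0|^{1/d}\le C'$, we have $c(A)\ge W$ when $\delta$ is small. This is the required inequality.

\medskip\noindent
{\bf Exactly one node $v$ is split.} We must show that $c(A)\ge w(v)$. Suppose not. Each strand counted in $b(A_0)$ contains a cut link or meets $v$. So $b(A_0)$ is bounded by an absolute constant, and Lemma \ref{lem:iso} gives $|A_0|\le a_0$ with $a_0$ absolute. We take $m=2a_0+1$. Neither terminal is in $A$, since otherwise $c(A)\ge W-C'\delta\rho a_0>w(v)$.

Let $v^+$ be the side of $v$ in $A$. Consider the following walks. A walk starts along any link at $v^+$. At a cluster, it continues along the same strand. At a port, it crosses to the other side and continues along any link there. It stops when it has run along a cut link or has come back to $v^+$.

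No walk comes back to $v^+$. Indeed, a shortest such walk would cross each port of $A_0$ at most once in each direction, so it would consist of at most $m$ pieces of strands. Each piece of a route is $O(\rho)$-close to an orbit arc in the tower. The walk ends $O(\rho)$-close to its initial point in $Z$, moving in the opposite direction. Its lift to $Y$ therefore gives an $\varepsilon_0$-U-turn with at most $m$ arcs, contrary to Proposition \ref{prop:tower}.

Let $\cD$ be the set of directed links which occur in the walks. Consider a directed crossing of a port of $A_0$, or a directed passage of a strand through a cluster with both sides in $A$. The weight which arrives at it by members of $\cD$ is at most the weight which leaves it by members of $\cD$. We now count the weight of $\cD$ once by initial points and once by end points. The weight $w(v)$ starts at $v^+$, and none ends there. So the members of $\cD$ which end outside $A$ weigh at least $w(v)$. They are distinct cut links, because every member of $\cD$ starts in $A$. Thus $c(A)\ge w(v)$, a contradiction.
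\end{proof}

\begin{Prop}\label{prop:path}
There is a path in $\Gamma$ from $s$ to $t$ which consists alternately of links and node edges, visits no node twice, and contains no forbidden excursion.
\end{Prop}
\begin{proof}
The forbidden excursions have total weight at most $W/2$, so the sum of $x$ over them is less than $1$. By Theorem \ref{thm:edmonds} and Proposition \ref{prop:odd}, some perfect matching of $\Gamma$ contains none of them. The node edges form a matching which covers all vertices except $s$ and $t$. The symmetric difference of the two matchings contains the required path.
\end{proof}

\begin{Prop}\label{prop:connect}
For every $\varepsilon>0$ there is a smooth even function $k$ with $\|k\|_{C^2}\le\varepsilon$ such that a Reeb orbit of $e^k\alpha$ meets $U$ and $V$.
\end{Prop}
\begin{proof}
We fix the constants in the following order. The numbers $\kappa$, $m_1$ and $m$ depend only on $d$. Choose $\eta\le1/40$ with $10C_\alpha\eta\le\varepsilon$, and then $N$ satisfying \eqref{eq:N}. Take the tower of Proposition \ref{prop:tower} for $N$ and $m$, and the metrics of Proposition \ref{prop:metric}. Then choose $\delta$, and finally $\rho$.

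Take the path of Proposition \ref{prop:path}. Apart from the two terminal links, its links are arcs of leaves or single points. Suppose it crosses a cluster at level $j$, with centre $z$ and radius $r$. There it has to pass between points $(j-1,z')$ and $(j,z'')$, in one direction or the other, where $z'$ and $z''$ lie within $G_j$-distance $2\eta r$ of $z$.

Use the chart $\Psi_y$ with $y=\varphi^{j-1}z$. The metric $G_j$ is conformal to $g_j$. So near $z$ the transverse distances in this chart are a constant multiple of the $G_j$-distances, up to a factor which tends to $1$ as $\rho\to0$. Apply Lemma \ref{lem:switch} with $\theta=10\eta$ and with the radius corresponding to $r/4$. We obtain an even function of $C^2$-norm at most $\varepsilon$ which joins the two points by a leaf. Its support in $Z$ lies in
\[
(j-1,j)\times B_{G_j}(z,r/3).
\]
By {\it 2} of Lemma \ref{lem:cluster}, these sets are disjoint for different clusters. Let $k$ be the sum of these functions over the clusters on the path. Then $\|k\|_{C^2}\le\varepsilon$.

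The links of the path do not meet the support of $k$. Indeed, the support lies over the $7\rho$-neighbourhood of $\Sigma$. An excursion which is not forbidden can meet this region only in one of its passages. A passage which belongs to a cluster is not part of a link. Any other passage stays outside the support, by {\it 2} of Lemma \ref{lem:cluster}.

Since the path uses each cluster at most once, its links and the joining arcs fit together to form a directed arc of a leaf of $e^k\alpha$. This arc enters the tower at a port of $P_s$, and its first crossing stays $O(\rho)$-close to the leaf of that port. The same holds for its last crossing and $P_t$. The prolongations in (P) miss the support of $k$ when $\rho$ is small. Hence the corresponding Reeb orbit in $Y$ meets $U$ and $V$.
\end{proof}

Lemma \ref{lem:countable} and Proposition \ref{prop:connect} prove the first assertion of Theorem \ref{thm:main}. The existence of an orbit meeting $U$ and $V$ is a $C^2$-open condition on the form. Let $U$ and $V$ run through a countable base of $Y$. For a residual set of forms, the union of the orbits through each basic open set is then open and dense in $Y$. By Baire's theorem such a form has a dense orbit. This completes the proof of Theorem \ref{thm:main}, and hence of Theorem \ref{thm:finsler}.

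\end{document}
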